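\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathrsfs}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}

\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Ftwo}{\mathbb{F}_2}

\begin{document}
\title{On the non-existence of a generic C*-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fraïssé theory; Enforceable C*-algebras; Property (T)}

\begin{abstract}
We prove that there is no enforceable C*-algebra: the C*-algebras which embed
into any given separable one form a meager set.
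There is no enforceable stably finite C*-algebra either.
By the same method, we find two existentially closed C*-algebras
which are not elementarily equivalent.
\end{abstract}

\maketitle

\section{Introduction}

The construction of Fraïssé~\cite{fraisse} assembles a class of finitely generated
structures into one countable structure, which is the typical inductive limit
of members of the class.
Ben Yaacov~\cite{benyaacov} developed it for metric structures.
Variants of his theory were used in~\cite{eagle} and~\cite{masumoto}
to describe the Jiang--Su algebra and the UHF algebras as typical limits.

In the version of Masumoto~\cite{masumoto}, both the objects
and the embeddings may be chosen at will.
Tuples are compared by how close they can be brought to each other in a joint embedding.
Besides joint embedding, amalgamation and continuity, one asks only that this distance
be separable, which is called the weak Polish property.
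One may look for a category whose limit is typical
among \emph{all} separable C*-algebras.
The category of all finitely generated C*-algebras lacks the weak Polish property,
by a theorem of Junge and Pisier~\cite{jungepisier},
but that does not exclude a smaller one.

A precise form of the question is due to Goldbring~\cite{goldbring}.
Two players build a C*-algebra by prescribing, in turn, finitely many strict norm
inequalities between its generators.
An algebra is \emph{enforceable} if the second player can guarantee
that the outcome is isomorphic to it.
Building on~\cite{gs}, Goldbring showed that the Cuntz algebra $\mathcal{O}_2$ is enforceable
if and only if Kirchberg's embedding problem has a positive solution.
He also proved a dichotomy: either an enforceable C*-algebra exists,
or every enforceable property is shared by continuum many non-isomorphic algebras.
Which alternative holds was left open.

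We show here that the second alternative holds.
More precisely, for any family of C*-algebras with the weak Polish property,
the generic C*-algebra embeds into no inductive limit of members of the family
(Theorem~\ref{thm:main}).
Thus no choice of objects and embeddings has a generic limit.
The non-existence of an enforceable algebra holds in every effectively axiomatized
universal class which contains the hyperfinite $\mathrm{II}_1$ factor,
in particular in the class of stably finite C*-algebras.
We also show that existentially closed C*-algebras are not all
elementarily equivalent (Theorem~\ref{thm:ec}).

For countable groups the corresponding facts go back to
Macintyre~\cite{macintyre1,macintyre2}; see also~\cite{hodges,gkl}.
They rest on finite systems of equations and inequations whose solutions
carry non-recursive information, and we follow that strategy.
The obstacle in the metric setting is that an open condition imposes
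its equations only up to a fixed error, which accumulates in a long computation.
(The lack of such tools for $\mathrm{II}_1$ factors is pointed out
in~\cite[after Question~3.18]{survey}.)
Moreover, the information has to survive small perturbations of the tuple.
We meet both requirements by recording a configuration of a machine
as the presence of a finite-dimensional representation
in an approximate representation of a Kazhdan group.
Presence is measured by a norm which is either close to~$1$
or bounded away from~$1$, so the error is removed after every step.
The steps themselves are restriction and induction of representations.

The use of such norms to separate tuples comes from
Voiculescu~\cite{voiculescu} and from~\cite{jungepisier}.
Property~(T) also underlies the recent non-hyperlinear groups~\cite{alt}
and non-MF groups (see the appendix of~\cite{fss} and the references there).
Our theorem contains a negative solution of Kirchberg's problem,
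for which we claim no priority:
to our recollection a solution using property~(T) was announced by OpenAI in 2026,
though we have not been able to consult it.
Non-embedding theorems of that kind eliminate particular candidates, such as $\mathcal{O}_2$.
The theorem proved here eliminates all separable candidates,
and its proof does not use them.

Section~2 introduces the space of C*-algebras and an omitting principle.
In Section~3 we translate a machine with two stacks into representations of a Kazhdan group,
and in Section~4 we show that the translation tolerates a fixed error.
The two main theorems are deduced in Section~5.

\section{Codes and joint embeddings}

This section describes the space in which genericity is measured,
and an invariant which is locally constant for the distance of joint embeddings.
All C*-algebras are unital and non-zero, and all subalgebras and embeddings are unital.

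Let $\mathcal{P}$ be the free unital $*$-algebra over $\mathbb{Q}(i)$ on $x_1, x_2, \dots$.
A sequence $(a_j)$ of contractions in a C*-algebra defines a function
\[
	\nu(p) := \|p(a_1, a_2, \dots)\|
\]
on the square matrices $p$ over $\mathcal{P}$.
We call $\nu$ a \emph{code}.
It determines the C*-algebra $\mathcal{A}_\nu$ generated by the sequence.
The set of codes, with the topology of pointwise convergence, is denoted by $\mathcal{X}$.

By a \emph{constraint} we mean a finite disjunction of non-strict polynomial inequalities,
with rational coefficients, in finitely many of the numbers $\nu(p)$.
A function $\nu$ is a code exactly when it is a C*-seminorm on each $M_k(\mathcal{P})$
and satisfies $\nu(p \oplus 0) = \nu(p)$, $\nu(1) = 1$ and $\nu(x_j) \leq 1$.
This is a recursively enumerable list of constraints.
We add to it the resulting computable bound on each $\nu(p)$.
In particular, $\mathcal{X}$ is compact and metrizable.
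Since a code is determined by its values on $\mathcal{P}$,
compactness shows that these values already induce the topology.

\begin{dfn}
Let $\mathscr{C}$ be a class of separable C*-algebras which is closed under
isomorphisms and subalgebras, and put
$\mathcal{X}_\mathscr{C} := \{\nu \in \mathcal{X} \mid \mathcal{A}_\nu \in \mathscr{C}\}$.
We call $\mathscr{C}$ \emph{effective} if $\mathcal{X}_\mathscr{C}$ is defined by
a recursively enumerable list of constraints.
It has the \emph{joint embedding property} (JEP) if any two members embed into a third.
\end{dfn}

\begin{expl}\label{expl:classes}
The following classes are effective.
\begin{enumerate}[label=(\arabic*)]
\item
	The class of all separable C*-algebras.
\item
	The stably finite ones. For each square matrix $p$, require that
	$\nu(p^*p - 1) \geq 1$ or $\nu(pp^* - 1) \leq \nu(p^*p - 1)$.
\item
	Those with a tracial state. By the Hahn--Banach theorem, it is enough to require
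	$\nu\bigl(1 - \sum_j (p_jq_j - q_jp_j)\bigr) \geq 1$
	for all finite families $p_j, q_j \in \mathcal{P}$.
\end{enumerate}
Minimal tensor products show that the first and the third have JEP.
\end{expl}

For these classes, the game of~\cite[Section~2]{goldbring} is the Banach--Mazur game
on $\mathcal{X}_\mathscr{C}$, played with a basis of open sets.
By~\cite[Theorem~8.33]{kechris}, a property is therefore enforceable
if and only if it holds on a comeager set of codes.
Accordingly, a member of an effective class $\mathscr{C}$ is called \emph{enforceable}
if its codes form a comeager subset of $\mathcal{X}_\mathscr{C}$.

Following~\cite[Section~4]{masumoto}, we define the distance of two $r$-tuples,
possibly lying in different C*-algebras, by
\[
	d(\bar{a}, \bar{b}) := \inf_{\iota, \eta} \max_j \|\iota(a_j) - \eta(b_j)\|,
\]
where $\iota$ and $\eta$ embed $C^*(\bar{a})$ and $C^*(\bar{b})$ into a common C*-algebra.

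\begin{dfn}
A family of C*-algebras has the \emph{weak Polish property} (WPP) if, for each $r$,
the $r$-tuples in its members form a separable space with respect to $d$.
\end{dfn}

\begin{expl}\label{expl:wpp}
A family consisting of one separable algebra has WPP.
So does the family of objects of any Fraïssé category $\mathscr{K}$ of C*-algebras
in the sense of~\cite{masumoto}, even if they carry extra structure such as a trace.
Indeed, every tuple in an object extends to an ordered generator,
and $d$ is dominated by the separable pseudo-metric $d^\mathscr{K}$ of that paper.
\end{expl}

\begin{dfn}\label{dfn:test}
A \emph{test} consists of rational numbers $\alpha < \beta$ and a computable sequence
$(h_m)_{m \in \mathbb{N}}$ of square matrices of $*$-polynomials over $\mathbb{Q}(i)$
in $r$ variables, such that
\[
	\|h_m(\bar{a}) - h_m(\bar{b})\| \leq \max_j \|a_j - b_j\|
\]
for all $m$ and all $r$-tuples $\bar{a}, \bar{b}$ in a common C*-algebra.
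A tuple $\bar{a}$ \emph{displays} a set $Y \subseteq \mathbb{N}$ if
$\|h_m(\bar{a})\| \geq \beta$ for $m \in Y$ and $\|h_m(\bar{a})\| \leq \alpha$ for $m \notin Y$.
\end{dfn}

We fix a test for the rest of this section.

\begin{lem}\label{lem:countable}
If $\bar{a}$ and $\bar{b}$ display different sets, then $d(\bar{a}, \bar{b}) \geq \beta - \alpha$.
The tuples in the members of a family with WPP display only countably many sets.
\end{lem}

\begin{proof}
Embeddings preserve the norms of matrices.
Hence $\bar{a} \mapsto (\|h_m(\bar{a})\|)_m$ is $1$-Lipschitz from $d$ to the uniform distance.
Tuples which display different sets have images at distance at least $\beta - \alpha$.
This proves the first claim.
The second follows because a uniformly separated subset of a separable space is countable.
\end{proof}

The next proposition is a metric form of Macintyre's omitting argument~\cite{macintyre1}.

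\begin{prop}\label{prop:omit}
Let $\mathscr{C}$ be effective and $Y \subseteq \mathbb{N}$ be non-recursive.
Then the set of $\nu \in \mathcal{X}_\mathscr{C}$ such that
some tuple in $\mathcal{A}_\nu$ displays $Y$ is meager.
\end{prop}

\begin{proof}
Take rational numbers $\alpha < \alpha' < \beta' < \beta$.
For $\bar{p} \in \mathcal{P}^r$, let $F_{\bar{p}}$ be the closed set of all
$\nu \in \mathcal{X}_\mathscr{C}$ with
\[
	\nu\bigl(h_m(\bar{p})\bigr) \geq \beta' \quad (m \in Y), \qquad
	\nu\bigl(h_m(\bar{p})\bigr) \leq \alpha' \quad (m \notin Y).
\]
The image of $\mathcal{P}$ is dense in $\mathcal{A}_\nu$ and the $h_m$ are uniformly Lipschitz,
so the countably many sets $F_{\bar{p}}$ cover the set in question.

Suppose that some $F_{\bar{p}}$ has an interior point.
Then it includes a nonempty set $K$ which is cut out of $\mathcal{X}_\mathscr{C}$
by finitely many constraints.
For each $m$, exactly one of the two conditions
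\[
	\nu\bigl(h_m(\bar{p})\bigr) \leq \alpha', \qquad \nu\bigl(h_m(\bar{p})\bigr) \geq \beta'
\]
has no solution in $K$, namely the first if $m \in Y$ and the second otherwise.
By compactness, that condition contradicts finitely many of the constraints defining $K$.
Solvability of finitely many constraints in real numbers is decidable by Tarski's theorem.
Searching for the two contradictions in parallel thus decides whether $m \in Y$,
contrary to the assumption on $Y$.
\end{proof}

\section{Kazhdan groups and stacks}

We now associate a finite-dimensional representation of a Kazhdan group to each word,
in such a way that appending a letter corresponds to induction.

Let $\Sigma$ be a finite alphabet, $\Sigma^*$ the set of words, and $\varnothing$ the empty word.
Let $R := \Ftwo\langle \Sigma \rangle$ be the free associative algebra, and put
\[
	\Gamma := \operatorname{EL}_3(R), \qquad V := R^3, \qquad
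	H := V \rtimes \Gamma, \qquad G := H \times H.
\]
The group $\Gamma$ is generated by the elementary matrices $e_{ij}(1)$ and $e_{ij}(\ta)$
with $\ta \in \Sigma$, and these together with the standard basis of $V$ generate $H$.
We use two known theorems, valid for every finitely generated unital ring $R$:
the group $\operatorname{EL}_3(R)$ has property~(T)~\cite[Theorem~1.1]{ej},
and the pair $(R^2 \rtimes \operatorname{EL}_2(R), R^2)$ has relative
property~(T)~\cite{kassabov,ej}.
As $V$ is the sum of two coordinate planes, the pair $(H, V)$ has relative property~(T).
Hence $H$ and $G$ have property~(T).

Write $v \in V$ as a finite sum $\sum_w v_w w$ with $v_w \in \Ftwo^3$.
The characters of $V$ correspond to the functions $\chi \colon \Sigma^* \to \Ftwo^3$ via
$\langle \chi, v \rangle = (-1)^{\sum_w \chi(w) \cdot v_w}$.
For a word $w$, set
\[
	O_w := \{\chi \mid \chi(w) \neq 0
	\text{ and $\chi$ is supported on the suffixes of $w$}\},
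\]
where $w$ and $\varnothing$ count as suffixes.
For an extra symbol $\bot$, set $O_\bot := \{0\}$.
These sets are finite and pairwise disjoint.
They are also $\Gamma$-invariant.
Indeed, $e_{ij}(1)$ applies an invertible matrix to each value of $\chi$,
while $e_{ij}(\ta)$ adds $\chi_i(\ta w')$ to the coordinate $\chi_j(w')$ for each word $w'$.
Thus $H$ has a representation $\pi_w$ on $\ell^2(O_w)$ by signed permutation matrices,
\[
	\pi_w(v)\delta_\chi = \langle \chi, v \rangle \delta_\chi, \qquad
	\pi_w(\gamma)\delta_\chi = \delta_{\gamma\chi}
	\qquad (v \in V, \ \gamma \in \Gamma).
\]

The vectors without constant term form the $\Gamma$-submodule
$V^+ = \bigoplus_{\tb \in \Sigma} V\tb$.
The subgroup $H^+ := V^+ \rtimes \Gamma$ has index $8$ in $H$,
and the constant vectors $\Ftwo^3 \subseteq V$ are a transversal.
Right multiplication by a letter commutes with $\Gamma$, so we have homomorphisms
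\[
\begin{aligned}
	\theta_\ta &\colon H \to H^+, & (v, \gamma) &\mapsto (v\ta, \gamma), \\
	p_\ta &\colon H^+ \to H, & \Bigl(\sum_\tb v^{(\tb)}\tb, \gamma\Bigr)
	&\mapsto (v^{(\ta)}, \gamma),
\end{aligned}
\]
with $p_\ta \circ \theta_\ta = \operatorname{id}_H$.
The dual of $v \mapsto v\ta$ is the $\Gamma$-equivariant map given by
$(\partial_\ta\chi)(w) := \chi(w\ta)$.
Directly from the definitions, for a word $w$ we have
\begin{equation}\label{eq:partial}
\begin{aligned}
	\chi \in O_{w\ta} &\iff \partial_\ta\chi \in O_w
	\text{ and } \partial_\tb\chi = 0 \text{ for all } \tb \neq \ta, \\
	\chi \in O_\varnothing \cup O_\bot &\iff \partial_\tb\chi = 0 \text{ for all } \tb.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:induction}
For each word $w$ and letter $\ta$, there is an isometry
$J \colon \ell^2(O_w) \to \ell^2(O_{w\ta})$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item
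	$\pi_{w\ta}(g)J = J\pi_w(p_\ta(g))$ for all $g \in H^+$; and
\item
	the ranges of the eight isometries $\pi_{w\ta}(t)J$, $t \in \Ftwo^3$,
	are mutually orthogonal and span $\ell^2(O_{w\ta})$.
\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eq:partial}, the map $\chi \mapsto (\chi(\varnothing), \partial_\ta\chi)$
identifies $O_{w\ta}$ with $\Ftwo^3 \times O_w$.
Let $J\xi := 8^{-1/2}\,\xi \circ \partial_\ta$.
Then (i) holds on $\Gamma$ because $\partial_\ta$ is equivariant.
It holds on $V^+$ because
$\langle \chi, \sum_\tb v^{(\tb)}\tb \rangle = \langle \partial_\ta\chi, v^{(\ta)} \rangle$
for $\chi \in O_{w\ta}$.
The range of $J$ consists of the functions which do not depend on $\chi(\varnothing)$,
and $\pi_{w\ta}(t)$ is multiplication by $(-1)^{\chi(\varnothing) \cdot t}$.
This gives~(ii).
\end{proof}

Next we describe the machine.
Assume that $\Sigma$ contains a distinguished letter $\#$.
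A word is \emph{live} if it begins with $\#$.
The other words and the symbol $\bot$ are \emph{dead}.

\begin{dfn}
A \emph{machine} consists of a finite set $Q$ of states and a finite set $E$ of instructions.
A \emph{configuration} is a triple $(q, w_1, w_2)$ of a state and two live words,
called the stacks.
An instruction specifies a source $q$, a target $q'$, one of the two stacks,
a letter $\ta \neq \#$, and one of two types.
On the first stack, the two types allow the moves
\[
\begin{aligned}
	\text{push:}&\quad (q, w, w') \to (q', w\ta, w'), \\
	\text{pop:}&\quad (q, w\ta, w') \to (q', w, w'),
\end{aligned}
\]
and likewise on the second.
\end{dfn}

\begin{lem}\label{lem:machine}
There are an alphabet, a machine, configurations $c_+, c_-$
and a computable sequence $(c_m)$ of configurations such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item
	reachability by finitely many moves is an equivalence relation $\sim$,
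	and $c_+ \not\sim c_-$; and
\item
	no recursive set includes $X_+ := \{m \mid c_m \sim c_+\}$
	and is disjoint from $X_- := \{m \mid c_m \sim c_-\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take two disjoint, recursively enumerable, recursively inseparable sets,
and a deterministic Turing machine which halts exactly on their union
and reports which of them contains the input.
Simulate it in the usual way, keeping the two halves of the tape in the two stacks.
Each half lies above an end marker, which itself lies above $\#$.
A symbol is read by popping it, and the end marker is pushed back whenever it has been read.
We arrange that each state is the source either of a single push,
or only of pops of distinct letters from the same stack.
We also let the machine erase its tape before halting.
It then ends in one of two fixed configurations $c_+ \neq c_-$, from which there is no move.
Let $c_m$ be the initial configuration for the input $m$.

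So far the moves form the graph of a partial function.
Now add the reverse of each instruction, interchanging push and pop.
After this, one configuration is reachable from another exactly when
their forward orbits under the partial function meet.
Hence (i) holds, and $X_+, X_-$ are the two sets we started from.
\end{proof}

From now on this machine is fixed, and $C$ denotes the set of configurations $c \not\sim c_-$.
It is closed under moves and contains $c_+$.
For $\bw = (w_1, w_2)$, we write $O_\bw := O_{w_1} \times O_{w_2}$,
and $\pi_\bw := \pi_{w_1} \otimes \pi_{w_2}$ for the corresponding representation of $G$.

To each instruction $e$ we attach a subgroup $G_e \leq G$ of index at most $8$
and a homomorphism $\varphi_e \colon G_e \to G$.
If $e$ acts on the first stack with the letter $\ta$, these are
\[
\begin{aligned}
	\text{push:}&\quad G_e := H^+ \times H, & \varphi_e &:= p_\ta \times \operatorname{id}, \\
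	\text{pop:}&\quad G_e := G, & \varphi_e &:= \theta_\ta \times \operatorname{id}.
\end{aligned}
\]
For the second stack the factors are interchanged.
Given a finite-dimensional unitary representation $\pi$ of $G$, put
\[
	e\pi := \operatorname{Ind}_{G_e}^G(\pi \circ \varphi_e),
\]
and let $\operatorname{sp} \pi$ be the set of characters of $V \times V$ occurring in $\pi$.
Finally, for a state $q$, let $\Omega_q$ be the union of the sets $O_\bw$
such that either $(q, \bw) \in C$ or some entry of $\bw$ is dead.

\begin{lem}\label{lem:spectrum}
If $e$ has source $q$ and target $q'$ and $\operatorname{sp} \pi \subseteq \Omega_q$,
then $\operatorname{sp} e\pi \subseteq \Omega_{q'}$.
\end{lem}

\begin{proof}
By symmetry, let $e$ act on the first stack with the letter $\ta$.
Since $\ta \neq \#$, a word $w$ is live if and only if $w\ta$ is.

If $e$ is a pop, then $\operatorname{sp} e\pi$ consists of the pairs $(\partial_\ta\chi, \psi)$
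with $(\chi, \psi) \in \operatorname{sp} \pi$.
By~\eqref{eq:partial}, the map $\partial_\ta$ sends $O_{w\ta}$ into $O_w$,
and it sends the remaining sets $O_{w'}$ into $O_\bot$.

If $e$ is a push, then the restriction of $e\pi$ to $V^+ \times V$ is a multiple of
that of $\pi \circ \varphi_e$, because the transversal $\Ftwo^3$ centralizes this subgroup.
So every $(\chi, \psi) \in \operatorname{sp} e\pi$ satisfies
$(\partial_\ta\chi, \psi) \in \operatorname{sp} \pi$ and $\partial_\tb\chi = 0$ for $\tb \neq \ta$.
By~\eqref{eq:partial}, we have $\chi \in O_{w\ta}$ if $\partial_\ta\chi \in O_w$ for a word $w$,
and $\chi \in O_\varnothing \cup O_\bot$ if $\partial_\ta\chi = 0$.

In both cases the new pair of words either has a dead entry
or arises by a move from a configuration in $C$.
\end{proof}

Let $\mathcal{R}$ be the hyperfinite $\mathrm{II}_1$ factor, acting on $L^2(\mathcal{R})$.

\begin{prop}\label{prop:model}
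There are unitary representations $u_q \colon G \to \mathcal{R}$ for $q \in Q$,
an integer $N$, and elements $z_{e,1}, \dots, z_{e,N} \in \mathcal{R}$ for $e \in E$,
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item
	If $e$ has source $q$ and target $q'$, then $\sum_k z_{e,k}^*z_{e,k} = 1$ and
	\[
		u_{q'}(g)z_{e,k} = z_{e,k}u_q\bigl(\varphi_e(g)\bigr) \qquad (g \in G_e).
	\]
\item
	A configuration $(q, \bw)$ lies in $C$ if and only if
	$u_q \otimes \pi_\bw$ has a non-zero invariant vector.
\end{enumerate}
\end{prop}

\begin{proof}
List as $(q_j, \rho_j)$, $j \geq 1$, the pairs $(q, \pi_\bw)$ with $(q, \bw) \in C$,
together with the pairs formed by a state and the trivial representation.
A \emph{history} is a sequence $\eta = (j, e_1, \dots, e_l)$ with $l \geq 0$,
where the instructions form a path of states starting at $q_j$. Put
\[
	\rho_\eta := e_l \cdots e_1\rho_j, \qquad
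	\mu_\eta := 2^{-j}(16|E|)^{-l}/\dim \rho_j.
\]
Let $I_q$ be the set of histories whose path ends at $q$.
It is nonempty, and $\operatorname{sp} \rho_\eta \subseteq \Omega_q$ for $\eta \in I_q$
by Lemma~\ref{lem:spectrum}.
Since $\dim \rho_\eta \leq 8^l \dim \rho_j$, the sum
$M_q := \sum_{\eta \in I_q} \mu_\eta \dim \rho_\eta$ is finite.

Choose projections $(f_\eta)_{\eta \in I_q}$ in $\mathcal{R}$ with sum $1$
and traces $\mu_\eta \dim \rho_\eta / M_q$.
In each corner $f_\eta\mathcal{R}f_\eta$, choose a unital full matrix algebra of size
$\dim \rho_\eta$, and let $G$ act in it by $\rho_\eta$.
The sum of these representations is $u_q$.
The minimal projections of the $\eta$-th matrix algebra have trace $\mu_\eta/M_q$.

If $(q, \bw) \in C$, then $u_q$ contains $\pi_\bw$,
and $\pi_\bw \otimes \pi_\bw$ has an invariant vector because $\pi_\bw$ is real.
If a configuration $(q, \bw)$ is not in $C$, then $\Omega_q$ is disjoint from $O_\bw$.
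As $u_q$ is a direct sum of copies of the $\rho_\eta$ and the characters of $V \times V$
are real, $u_q \otimes \pi_\bw$ then has no non-zero vector fixed by $V \times V$.
This proves~(ii).

Take $N \geq 16|E|\max_{q, q'} M_{q'}/M_q$.
Regard $\mathcal{R}$ as the upper left corner of $M_N(\mathcal{R})$,
and extend its trace without normalizing.
Let $e$ lead from $q$ to $q'$ and let $\eta \in I_q$.
Appending $e$ gives a history $\eta e \in I_{q'}$,
and $\rho_\eta \circ \varphi_e$ is a subrepresentation of $\rho_{\eta e}|_{G_e}$.
So there are two systems of matrix units of size $\dim \rho_\eta$ in $M_N(\mathcal{R})$:
a system $(y_{ij})$ with sum of diagonal entries $f_\eta$,
and a system $(y'_{ij})$ under $1_N \otimes f_{\eta e}$.
With respect to these, $u_q \circ \varphi_e$ and $1_N \otimes u_{q'}|_{G_e}$
act by the same matrices.
The trace of $y'_{11}$ is $N\mu_{\eta e}/M_{q'}$,
which is at least the trace $\mu_\eta/M_q$ of $y_{11}$.
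Hence there is a partial isometry $y$ with $y^*y = y_{11}$ and $yy^* \leq y'_{11}$.
Then $z_\eta := \sum_i y'_{i1}yy_{1i}$ intertwines the two representations
and satisfies $z_\eta^*z_\eta = f_\eta$.
The ranges of the $z_\eta$ are orthogonal, since $\eta \mapsto \eta e$ is injective.
The strong sum $\sum_\eta z_\eta$ is therefore an isometric column,
and its entries satisfy~(i).
\end{proof}

\section{Approximate solutions}

Our aim in this section is to show that finitely many of the relations
in Proposition~\ref{prop:model}, imposed up to a fixed error, suffice to run the machine.

Fix a finite generating set $S$ of $G$.
By property~(T) and uniform convexity of Hilbert space, there is a rational $\kappa > 0$ such that
\begin{equation}\label{eq:gap}
	\frac{1}{1 + |S|}\Bigl\|1 + \sum_{s \in S} \rho(s)\Bigr\| \leq 1 - 4\kappa
\end{equation}
for every unitary representation $\rho$ of $G$ without non-zero invariant vectors.
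If $\rho$ has such a vector, the left-hand side is $1$.

Let $r := |Q||S| + N|E|$.
We name the entries of an $r$-tuple $\bar{a}$ as $u_{q,s}$ and $z_{e,k}$,
where $q \in Q$, $s \in S$, $e \in E$ and $k \leq N$.
For a configuration $c = (q, \bw)$, set
\[
	h_c(\bar{a}) := \frac{1}{1 + |S|}\Bigl(1 + \sum_{s \in S} u_{q,s} \otimes \pi_\bw(s)\Bigr),
	\qquad \lambda_c(\bar{a}) := \|h_c(\bar{a})\|.
\]
The matrices $\pi_\bw(s)$ are unitary, have integer entries, and can be computed from $\bw$.
Thus the sequence $(h_{c_m})$ with $\alpha := 1 - 3\kappa$ and $\beta := 1 - \kappa$
is a test in the sense of Definition~\ref{dfn:test}.
Henceforth ``display'' refers to this test.

Fix a word in $S^{\pm 1}$ for each $g \in G$, and let $u_q(g)$ be its value on $(u_{q,s})_s$,
with adjoints in place of inverses.
Enumerate the words representing the identity as $W_1, W_2, \dots$,
and fix a finite generating set $S_e$ of each $G_e$.

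\begin{dfn}
The \emph{defect} $D_n(\bar{a})$ is the maximum of the following finitely many numbers:
\begin{itemize}
\item
	$\|u_{q,s}^*u_{q,s} - 1\|$ and $\|u_{q,s}u_{q,s}^* - 1\|$;
\item
	$\|W_j((u_{q,s})_s) - 1\|$ for $j \leq n$;
\item
	$\|\sum_k z_{e,k}^*z_{e,k} - 1\|$;
\item
	$\|u_{q'}(g)z_{e,k} - z_{e,k}u_q(\varphi_e(g))\|$,
	where $e$ leads from $q$ to $q'$ and $g \in S_e$;
\item
	$1 - \lambda_{c_+}(\bar{a})$ and $\lambda_{c_-}(\bar{a}) - (1 - 4\kappa)$.
\end{itemize}
\end{dfn}

Proposition~\ref{prop:model} provides a tuple $\bar{a}^0$ of contractions in $\mathcal{R}$ with
\begin{equation}\label{eq:model}
	D_n(\bar{a}^0) = 0 \quad (n \in \mathbb{N}), \qquad
	\lambda_c(\bar{a}^0) = 1 \quad (c \in C).
\end{equation}

\begin{thm}\label{thm:robust}
For all sufficiently large $n$, every tuple $\bar{a}$ of contractions with
$D_n(\bar{a}) \leq 1/n$, in any C*-algebra, has the following properties.
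\begin{enumerate}[label=\textup{(\roman*)}]
\item
	No configuration $c$ satisfies $1 - 3\kappa \leq \lambda_c(\bar{a}) \leq 1 - \kappa$.
\item
	If $c \to c'$ is a move and $\lambda_c(\bar{a}) > 1 - \kappa$,
	then $\lambda_{c'}(\bar{a}) > 1 - \kappa$.
\end{enumerate}
\end{thm}

\begin{proof}
The hypothesis becomes stronger as $n$ grows.
So if the theorem is false, then for each $n$ there is a counterexample
$\bar{a}^n = (u^n_{q,s}, z^n_{e,k})$, acting faithfully on a Hilbert space $K_n$.
Fix a free ultrafilter $\omega$.

Let $c^n = (q, \bw_n)$ be any sequence of configurations with a common state.
The operators $u^n_{q,s} \otimes \pi_{\bw_n}(s)$ act on the Hilbert space ultraproduct of
the spaces $K_n \otimes \ell^2(O_{\bw_n})$.
There they are unitary and satisfy all relations of $G$, so they define a representation $\rho$.
The operator $\rho(g)$ is given by the sequence $u^n_q(g) \otimes \pi_{\bw_n}(g)$.
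The norm of an operator on the ultraproduct is the limit of the norms.
By~\eqref{eq:gap}, we conclude that
\begin{equation}\label{eq:dichotomy}
	\lim_{n \to \omega} \lambda_{c^n}(\bar{a}^n)
	\begin{cases}
		= 1 & \text{if $\rho$ has a non-zero invariant vector}, \\
		\leq 1 - 4\kappa & \text{otherwise}.
	\end{cases}
\end{equation}
As the sequence $(c^n)$ was arbitrary and $Q$ is finite,
$\bar{a}^n$ satisfies (i) for $\omega$-almost all $n$.

It follows that (ii) fails for $\omega$-almost all $n$, say at a move $c^n \to c'^n$.
Since $E$ is finite, we may assume that these moves come from one instruction $e$,
and by symmetry that $e$ acts on the first stack, with the letter $\ta$.
Let $\rho$ and $\rho'$ be the representations associated with $(c^n)$ and $(c'^n)$.
By~\eqref{eq:dichotomy}, $\rho$ has an invariant unit vector $\xi$, while $\rho'$ has none.
We shall produce a non-zero invariant vector for $\rho'$.
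Write $w_n$ and $w_n\ta$ for the first stacks of the two configurations, in the appropriate order,
and let $J_n$ be the isometry of Lemma~\ref{lem:induction} for $w_n$ and $\ta$.
We regard $\Ftwo^3$ as a subgroup of the first factor of $G$.

Suppose first that $e$ is a push.
Let $Z_k$ be the operator between the two ultraproducts given by
$z^n_{e,k} \otimes J_n \otimes 1$. Then $\sum_k Z_k^*Z_k = 1$.
By Lemma~\ref{lem:induction}~(i) and the definition of $D_n$, the equation
\begin{equation}\label{eq:intertwine}
	\rho'(g)Z_k = Z_k\rho\bigl(\varphi_e(g)\bigr)
\end{equation}
holds for $g \in S_e$, and hence for all $g \in G_e$.
So for some $k$ the vector $\zeta := Z_k\xi$ is non-zero and $G_e$-invariant.
Since $\Ftwo^3$ is a transversal for $G_e$, the vector
$\sum_{t \in \Ftwo^3} \rho'(t)\zeta$ is $G$-invariant.
Its eight summands are mutually orthogonal by Lemma~\ref{lem:induction}~(ii),
so it is non-zero.

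Suppose next that $e$ is a pop.
This time let $Z_k$ be given by $z^n_{e,k} \otimes J_n^* \otimes 1$.
From $p_\ta \circ \theta_\ta = \operatorname{id}$ and Lemma~\ref{lem:induction}~(i) we get
$\pi_{w_n}(g)J_n^* = J_n^*\pi_{w_n\ta}(\theta_\ta(g))$ for $g \in H$.
Hence~\eqref{eq:intertwine} holds for all $g \in G$, and each $Z_k\xi$ is $G$-invariant.
The operator $P := \sum_k Z_k^*Z_k$ is the projection given by $1 \otimes J_nJ_n^* \otimes 1$.
By Lemma~\ref{lem:induction}~(ii), we have $\sum_{t \in \Ftwo^3} \rho(t)P\rho(t)^* = 1$.
Since $\xi$ is invariant, this yields
\[
	\sum_k \|Z_k\xi\|^2 = \langle P\xi, \xi \rangle = 1/8.
\]
So some $Z_k\xi$ is non-zero, and we have a contradiction in both cases.
\end{proof}

Fix $n > 1/\kappa$ as in the theorem, and write $D := D_n$ and $\delta := 1/n$.
A tuple of contractions with $D(\bar{a}) \leq \delta$ will be called
an \emph{approximate solution}.

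\begin{cor}\label{cor:display}
Every approximate solution displays a set which includes $X_+$ and is disjoint from $X_-$.
In particular, this set is not recursive.
\end{cor}

\begin{proof}
Put $T := \{c \mid \lambda_c(\bar{a}) > 1 - \kappa\}$.
By Theorem~\ref{thm:robust}~(i), the tuple $\bar{a}$ displays $\{m \mid c_m \in T\}$.
By~(ii), the set $T$ is a union of $\sim$-classes.
Since $\delta < \kappa$, it contains $c_+$ and does not contain $c_-$.
Now apply Lemma~\ref{lem:machine}.
\end{proof}

\section{Generic and existentially closed C*-algebras}

In this last section we combine Corollary~\ref{cor:display} with the results of Section~2.
Inductive limits are taken along embeddings.

\begin{thm}\label{thm:main}
Let $\mathscr{C}$ be an effective class which contains
every separable C*-subalgebra of $\mathcal{R}$.
Then there is a nonempty open set $U \subseteq \mathcal{X}_\mathscr{C}$,
which is dense if $\mathscr{C}$ has JEP, with the following property.
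For every family $\mathscr{F}$ of C*-algebras with WPP, the set
\[
	\{\nu \in U \mid \text{$\mathcal{A}_\nu$ embeds into an inductive limit
	of members of $\mathscr{F}$}\}
\]
is meager. In particular, $\mathscr{C}$ has no enforceable member.
\end{thm}

\begin{proof}
Let $U$ be the set of codes in $\mathcal{X}_\mathscr{C}$ for which
$D(x_{k+1}, \dots, x_{k+r}) < \delta$ holds for some $k$.
It is open, and it is nonempty by~\eqref{eq:model}.
Suppose that $\mathscr{C}$ has JEP.
A nonempty basic open set involves only finitely many variables $x_1, \dots, x_k$,
and is realized in some $\mathcal{A} \in \mathscr{C}$.
Embed $\mathcal{A}$ and $C^*(\bar{a}^0)$ into a common member of $\mathscr{C}$,
and interpret the next $r$ variables as $\bar{a}^0$ and the others as $0$.
This gives a point of $U$ in the basic open set, so $U$ is dense.

Let $\mathscr{Y}$ be the collection of sets displayed by approximate solutions
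in members of $\mathscr{F}$.
It is countable by Lemma~\ref{lem:countable},
and its members are non-recursive by Corollary~\ref{cor:display}.
Let $\nu$ belong to the set in the statement.
Then $\mathcal{A}_\nu$ contains a tuple $\bar{a}$ of contractions with $D(\bar{a}) < \delta$.
Inside the inductive limit, approximate $\bar{a}$ by a tuple $\bar{b}$ of contractions
from one member of $\mathscr{F}$, so closely that $D(\bar{b}) < \delta$
and $d(\bar{a}, \bar{b}) < 2\kappa$.
Both tuples display sets, and by Lemma~\ref{lem:countable} they display the same set.
Thus some tuple in $\mathcal{A}_\nu$ displays a member of $\mathscr{Y}$.
By Proposition~\ref{prop:omit}, such codes form a countable union of meager sets.

Finally, let $\mathscr{F}$ consist of a single algebra $\mathcal{B} \in \mathscr{C}$.
The codes of $\mathcal{B}$ are then meager in $U$.
By the Baire category theorem they are not comeager in $\mathcal{X}_\mathscr{C}$.
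\end{proof}

\begin{cor}\label{cor:enforceable}
\begin{enumerate}[label=\textup{(\roman*)}]
\item
	There is no enforceable C*-algebra, no enforceable stably finite C*-algebra,
	and no enforceable C*-algebra among those with a tracial state.
\item
	For every Fraïssé category $\mathscr{K}$ of C*-algebras,
	the codes of the subalgebras of inductive limits of objects of $\mathscr{K}$
	form a meager subset of $\mathcal{X}$.
\item
	Every enforceable property of C*-algebras is shared by continuum many
	separable C*-algebras, none of which embeds into another.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (i) and (ii) follow from Examples~\ref{expl:classes} and~\ref{expl:wpp}.
For (iii), note that the set of pairs $(\nu, \nu')$ such that $\mathcal{A}_\nu$
embeds into $\mathcal{A}_{\nu'}$ is analytic,
because an embedding is specified by a Cauchy sequence in $\mathcal{P}$ for each generator.
For each fixed $\nu'$, its section is meager by Theorem~\ref{thm:main}.
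By the Kuratowski--Ulam theorem the set is meager in $\mathcal{X}^2$.
Mycielski's theorem~\cite[Theorem~19.1]{kechris} now gives the required Cantor set of codes
inside any dense $G_\delta$ subset of $\mathcal{X}$.
\end{proof}

We turn to the second application.
A C*-algebra $\mathcal{A}$ is \emph{existentially closed} if every finite system of strict
norm inequalities with parameters from $\mathcal{A}$, which is solvable by contractions
in some extension of $\mathcal{A}$, is solvable by contractions in $\mathcal{A}$.
Every separable C*-algebra embeds into a separable existentially closed one,
and being existentially closed is
enforceable~\cite[Section~1.1 and Proposition~2.10]{goldbring}.
Norms of matrices may be used freely in formulas.
Indeed, they are continuous on $\mathcal{X}$,
so by the Stone--Weierstrass theorem they are uniform limits of quantifier-free formulas.

With all variables ranging over the unit ball, and with $t_+ := \max\{t, 0\}$, define
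\[
\begin{aligned}
	\Delta(\bar{a}, \bar{b}) &:= \inf_y \max\Bigl\{\|y^*y - 1\|, \
	\max_j \|y^*a_jy - b_j\|\Bigr\}, \\
	\sigma &:= \inf_{\bar{a}} \max\Bigl\{\bigl(D(\bar{a}) - \delta/2\bigr)_+, \
	\sup_{\bar{b}} \min\bigl\{\bigl(\delta/2 - D(\bar{b})\bigr)_+, \
	\Delta(\bar{a}, \bar{b})\bigr\}\Bigr\}.
\end{aligned}
\]
The value $\sigma^\mathcal{A}$ depends only on the elementary equivalence class of $\mathcal{A}$.

\begin{thm}\label{thm:ec}
There is a separable existentially closed C*-algebra $\mathcal{A}$ with $\sigma^\mathcal{A} = 0$,
whereas the inequality $\sigma \geq \delta/4$ is enforceable.
Consequently, there are two separable existentially closed C*-algebras
which are not elementarily equivalent.
\end{thm}

\begin{proof}
Choose a representative of each isomorphism type of $r$-tuples of contractions
with defect at most $\delta/2$, and let $\bar{a}$ be their direct sum.
The norm of a matrix of $*$-polynomials in $\bar{a}$ is the supremum of its norms
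in the summands. Hence $D(\bar{a}) \leq \delta/2$.
Moreover, for every tuple $\bar{b}$ of contractions with $D(\bar{b}) \leq \delta/2$
there is a $*$-homomorphism $\phi \colon C^*(\bar{a}) \to C^*(\bar{b})$ with $\phi(a_j) = b_j$.

Let $\mathcal{A}$ be a separable existentially closed algebra containing $\bar{a}$,
and take such a $\bar{b}$ in $\mathcal{A}$.
Start with a faithful representation $\rho_0$ of $\mathcal{A}$.
Given $\rho_l$, extend $\rho_l \circ \phi$ to a unital completely positive map on $\mathcal{A}$
by Arveson's theorem.
Stinespring's theorem then gives a representation $\rho_{l+1}$ of $\mathcal{A}$
and an isometry $y_l$ with $y_l^*\rho_{l+1}(a_j)y_l = \rho_l(b_j)$.
In the faithful representation $\bigoplus_l \rho_l$, the shift $y$ defined by the $y_l$
is an isometry with $y^*a_jy = b_j$.
Since $\mathcal{A}$ is existentially closed, $\Delta(\bar{a}, \bar{b}) = 0$ in $\mathcal{A}$.
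Therefore $\sigma^\mathcal{A} = 0$.

Now let $\mathcal{B}$ be any existentially closed algebra with $\sigma^\mathcal{B} < \delta/4$.
Then $\mathcal{B}$ contains an approximate solution $\bar{a}'$ such that
$\Delta(\bar{a}', \bar{b}) < \delta/4 < \kappa$
for every tuple $\bar{b}$ of contractions in $\mathcal{B}$ with $D(\bar{b}) \leq \delta/4$.
We claim that $\bar{a}'$ displays $\mathbb{N} \setminus X_-$.

Let $m \notin X_-$, so that $c_m \in C$.
Apply~\eqref{eq:model} in the extension $\mathcal{B} \otimes_{\min} C^*(\bar{a}^0)$.
By existential closedness, $\mathcal{B}$ contains a tuple $\bar{b}$ of contractions with
$D(\bar{b}) < \delta/4$ and $\lambda_{c_m}(\bar{b}) > 1 - \kappa$.
If the contraction $y$ witnesses $\Delta(\bar{a}', \bar{b}) < \kappa$, then
\[
	\bigl\|(y^* \otimes 1)h_{c_m}(\bar{a}')(y \otimes 1) - h_{c_m}(\bar{b})\bigr\| < \kappa.
\]
It follows that $\lambda_{c_m}(\bar{a}') > 1 - 2\kappa$,
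so $m$ lies in the set displayed by $\bar{a}'$.
That set is disjoint from $X_-$ by Corollary~\ref{cor:display}, which proves the claim.

The set $\mathbb{N} \setminus X_-$ is not recursive.
By Proposition~\ref{prop:omit}, for comeager many $\nu \in \mathcal{X}$
the algebra $\mathcal{A}_\nu$ is existentially closed and contains no tuple displaying this set.
For these $\nu$ the claim gives $\sigma^{\mathcal{A}_\nu} \geq \delta/4$.
\end{proof}

\begin{rem}
The hypothesis on $\mathcal{R}$ in Theorem~\ref{thm:main} was used only to ensure
that $C^*(\bar{a}^0)$ belongs to $\mathscr{C}$.
This algebra has non-trivial projections, so the theorem does not apply
to classes of projectionless C*-algebras.
\end{rem}

\begin{thebibliography}{99}

\bibitem{alt}
V.~Alekseev, J.~Liu and A.~Thom,
\emph{Spectral gap, internality of relative commutants, and non-hyperlinear groups},
arXiv:2609.37761.

\bibitem{benyaacov}
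I.~Ben Yaacov, \emph{Fraïssé limits of metric structures},
J. Symb. Log. \textbf{80} (2015), 100--115.

\bibitem{eagle}
C.~J. Eagle, I.~Farah, B.~Hart, B.~Kadets, V.~Kalashnyk and M.~Lupini,
\emph{Fraïssé limits of C*-algebras}, J. Symb. Log. \textbf{81} (2016), 755--773.

\bibitem{ej}
M.~Ershov and A.~Jaikin-Zapirain,
\emph{Property (T) for noncommutative universal lattices},
Invent. Math. \textbf{179} (2010), 303--347.

\bibitem{fss}
F.~Fournier-Facio, R.~Sauer and E.~Schesler,
\emph{Higher Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem{fraisse}
R.~Fraïssé, \emph{Sur l'extension aux relations de quelques propriétés des ordres},
Ann. Sci. École Norm. Sup. (3) \textbf{71} (1954), 363--388.

\bibitem{goldbring}
I.~Goldbring, \emph{Enforceable operator algebras},
J. Inst. Math. Jussieu \textbf{20} (2021), 31--63; arXiv:1706.09048.

\bibitem{survey}
I.~Goldbring, \emph{Model theory and ultrapower embedding problems in operator algebras},
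arXiv:2210.01223.

\bibitem{gkl}
I.~Goldbring, S.~Kunnawalkam Elayavalli and Y.~Lodha,
\emph{Generic algebraic properties in spaces of enumerated groups},
Trans. Amer. Math. Soc. \textbf{376} (2023), 6245--6282.

\bibitem{gs}
I.~Goldbring and T.~Sinclair, \emph{On Kirchberg's embedding problem},
J. Funct. Anal. \textbf{269} (2015), 155--198.

\bibitem{hodges}
W.~Hodges, \emph{Building models by games}, Cambridge University Press, 1985.

\bibitem{jungepisier}
M.~Junge and G.~Pisier,
\emph{Bilinear forms on exact operator spaces and $B(H) \otimes B(H)$},
Geom. Funct. Anal. \textbf{5} (1995), 329--363.

\bibitem{kassabov}
M.~Kassabov, \emph{Universal lattices and unbounded rank expanders},
Invent. Math. \textbf{170} (2007), 297--326.

\bibitem{kechris}
A.~S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{macintyre1}
A.~Macintyre, \emph{Omitting quantifier-free types in generic structures},
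J. Symb. Log. \textbf{37} (1972), 512--520.

\bibitem{macintyre2}
A.~Macintyre, \emph{On algebraically closed groups},
Ann. of Math. (2) \textbf{96} (1972), 53--97.

\bibitem{masumoto}
S.~Masumoto, \emph{On a generalized Fraïssé limit construction},
arXiv preprint, November 2016.

\bibitem{voiculescu}
D.~Voiculescu, \emph{Property T and approximation of operators},
Bull. London Math. Soc. \textbf{22} (1990), 25--30.

\end{thebibliography}

\end{document}
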